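\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\A[1]{\mathbb{A}^{#1}}
\newcommand\PP{\mathbb{P}}
\newcommand\Gm{\mathbb{G}_m}
\newcommand\FF{\mathbb{F}}
\newcommand\sO{\mathcal{O}}
\newcommand\sM{\mathcal{M}}
\newcommand\sI{\mathcal{I}}
\newcommand\sR{\mathcal{R}}
\newcommand\Olog{\Omega^{\log}}
\newcommand\ol[1]{\overline{#1}}
\newcommand\etale{\'etale}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\dlog}{dlog}
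\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Alterations \'etale over an affine open subset]{Alterations that are \'etale over an arbitrary smooth affine open subset}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In positive characteristic, de Jong's alteration can be chosen finite and
\etale{} over any given smooth affine open subset. Thus every smooth affine
variety has a finite \etale{} covering which is the complement of a strict
normal crossings divisor in a smooth projective variety.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a variety over a perfect field $k$ of characteristic $p>0$ and let
$U\subseteq X$ be a non-empty smooth open subset. By de Jong's
theorem~\cite[Thm.~4.1]{dJ} there is a diagram
\begin{equation}\tag{$*$}\label{E:alteration}
\vcenter{\xymatrix{U'\ar@{^{(}->}[r]\ar[d] & X'\ar@{^{(}->}[r]\ar[d]^{\pi} & \ol{X}{}'\\
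U\ar@{^{(}->}[r] & X\ar@{}[ul]|\square}}
\end{equation}
in which $\pi$ is an alteration, $X'$ is open in a smooth projective variety
$\ol{X}{}'$, and $\ol{X}{}'\setminus U'$ is a strict normal crossings divisor.
Resolution of singularities predicts that $U'\to U$ can be made an isomorphism.
Resolution is known up to dimension three~\cite{CP}. In higher dimension, de
Jong's method makes $U'\to U$ generically \etale{}, but it also ramifies and
blows up $U$, where there was nothing to resolve. The problem is how much of
the smooth locus can be protected.

We show that every \emph{affine} open subset of the smooth locus can be
protected, in every dimension and for every $p$.

\begin{remark}
If $U$ is simply connected, then a diagram~\eqref{E:alteration} with $U'\to U$
finite and \etale{} is a resolution of the pair $(X,X\setminus U)$. So one
cannot treat all $U$ without proving resolution in these cases. The point of
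assuming that $U$ is affine is that it then has very many wildly ramified
\etale{} coverings.
\end{remark}

\begin{theorem}\label{T:main}
Let $X$ be a variety over a perfect field $k$ of characteristic $p>0$ and let
$U\subseteq X$ be a non-empty smooth affine open subset. Then there is a smooth
projective variety $\ol{X}{}'$, an open subset $X'\subseteq \ol{X}{}'$ and an
alteration $\pi\colon X'\to X$ with the following properties, where
$U'=\pi^{-1}(U)$.
\begin{enumerate}[\upshape(i)]
\item The morphism $U'\to U$ is finite and \etale{}.\label{TI:etale}
\item $\ol{X}{}'\setminus U'$ is a strict normal crossings divisor, and
$\ol{X}{}'\setminus X'$ is a union of some of its components.\label{TI:snc}
\item If a connected finite \etale{} covering $U_1\to U$ is given, then we can
arrange that $U'\to U$ factors through $U_1$.\label{TI:cofinal}
\item If a morphism $U\to P$ to a proper $k$-scheme is given, then we can
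arrange that $U'\to P$ extends to $\ol{X}{}'$.\label{TI:extend}
\end{enumerate}
\end{theorem}

A variety is an integral separated scheme of finite type over $k$. An
alteration is a proper, surjective and generically finite morphism of
varieties.

\begin{remark}
We do not claim that $U'\to U$ is Galois and we do not control its degree. In
particular, the theorem does not contain the refinements of de Jong's theorem
due to Gabber~\cite[Exp.~X]{ILO} and Temkin~\cite{Te}, which concern the degree.
\end{remark}

\begin{remark}
In general no finite \etale{} covering of $U$ has \etale{} coordinates
(Example~\ref{E:canonical}), but some finite \etale{} covering $W$ of a normal
bundle of $U$ does. We run de Jong's induction on $W$, allowing purely
inseparable base changes. The main difficulty is to come back down to $U$. We
need a multisection which is finite and \etale{} over $U$ and whose closure is
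transversal to the boundary. The first condition restricts the equations so
much that Bertini's theorem fails for them. We therefore add variables which
turn the functions on $W$ into $p$th powers up to small errors, locally along
the boundary. The errors, suitably rescaled, are coordinates on the boundary,
and they give just enough freedom for a Bertini argument.
\end{remark}

Section~\ref{S:examples} illustrates the obstacles. Coverings of affine space
are treated in Section~\ref{S:affine-space}, and Theorem~\ref{T:main} is proved
in Section~\ref{S:general}. Section~\ref{S:applications} contains three
consequences. Appendix~\ref{A:toroidal} collects the facts on toroidal
embeddings that we use and Appendix~\ref{A:auxiliary} contains two standard
lemmas.

The closest earlier result that we know of is that of Bhatt and
Snowden~\cite{BS}, who make the alteration \etale{} over some neighborhood of a
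prescribed smooth point. See~\cite{AO} for a survey of de Jong's method. We also
use several ideas from elsewhere. Adding $p$th powers to \etale{} coordinates to
make them finite is a device of Katz, Kedlaya~\cite{Ke} and
Achinger~\cite[Prop.~5.2.1]{Ac}. Tamagawa~\cite{Ta} uses equations with constant
derivative to construct finite \etale{} multisections. The quadratic change of
coordinates in Lemma~\ref{L:shear} is adapted from Achinger's Bertini theorem,
which rests on the work of Saito~\cite{Sa}. Functions that are locally $p$th
powers up to a small error appear, on curves, in the construction of Tango and
Raynaud~\cite{Ra}.

\section{Examples}\label{S:examples}

Until the end of Section~\ref{S:general}, the field $k$ is algebraically closed
unless we say otherwise, and points are closed points.

\begin{example}\label{E:canonical}
Let $U$ be the complement of a smooth curve of bidegree $(1,2)$ in
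$\PP^1\times\PP^1$. Then $U$ is affine and its canonical class has infinite
order in $\operatorname{Pic}(U)\cong\mathbb{Z}$. Taking norms, we see that no
finite \etale{} covering of $U$ is \etale{} over $\A{2}$.
\end{example}

\begin{example}\label{E:artin-schreier}
Let $V\to\A{2}$ be the covering $w^p-w=x_1x_2^p$. With $\sigma=1/x_2$ and
$v=\sigma w$, the equation becomes $v^p-\sigma^{p-1}v=x_1$. This is a smooth
partial compactification of $V$ with smooth boundary $\sigma=0$. The closure of
\emph{every} fiber of $x_1$ meets the boundary with multiplicity $p$. Moreover,
the fiber $x_1=b$ is an affine line for $b\neq 0$ and a disjoint union of $p$
lines for $b=0$. In Section~\ref{S:affine-space} we remove such jumps by a change
of coordinates, and the multiplicity by a Frobenius base change.
\end{example}

\begin{example}
Let $M$ be a multiple of $p$, let $(x,\eta)$ be coordinates on $\A{2}$ and put
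$\tau=x^{M+1}-\eta^p$. Then $x=(\eta/x^{M/p})^p+\tau/x^M$. Along a boundary
divisor where $x$ has a pole and $\tau$ is regular, $x$ is thus a $p$th power up
to an error of high order. Definition~\ref{D:Z1} is a global version of this.
\end{example}

\begin{example}\label{E:tangency}
Consider $\A{3}$ with coordinates $(s,z,y)$ and boundary $s=0$, and suppose that
we may only use equations $f$ with $\partial f/\partial y=0$. Then $f=0$ is
tangent to the boundary wherever $f=\partial f/\partial z=0$. These are two
conditions on a surface, so we must expect tangencies. Now add a variable $t$
and use the coordinates $(t,s/t^p,z,y)$ near the boundary divisor $t=0$. The
function $s/t^p$ is killed by $\partial/\partial y$ and $\partial/\partial t$,
and it is a new coordinate along this divisor. Lemma~\ref{L:extra-variable} uses
this gain of one dimension.
\end{example}

\section{The case of affine space}\label{S:affine-space}

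Here we compactify coverings of affine space, up to an explicit purely
inseparable extension. For toroidal embeddings, log blow-ups, the groups $\sM_s$
and the spaces $\Olog(s)$, see Appendix~\ref{A:toroidal}.

\begin{definition}\label{D:adapted}
Let $y\colon S\to\A{N}$ be \etale{}. A projective toroidal embedding
$S\subseteq\ol{S}$ is \emph{adapted} to $y$ if
\begin{enumerate}[(a)]
\item some ample Cartier divisor, not necessarily effective, is supported on
$\ol{S}\setminus S$, and
\item for every point $s\in\ol{S}$ and every $j\leq N$, there are $j$ elements
of $\sM_s$ which are killed by
$\partial/\partial y_{j+1},\dots,\partial/\partial y_N$ and whose logarithmic
differentials are linearly independent in $\Olog(s)$.
\end{enumerate}
\end{definition}

Both conditions are preserved by log blow-ups.

\begin{lemma}\label{L:shear}
Let $V\to\A{d}\times\A{1}$ be finite and \etale{}, and let $(x_1,\dots,x_d,s)$
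be the coordinates. For general $c,c'\in k^d$, all fibers of the morphism
$$(x_i-c_is^{2p}-c'_is^p)_{1\leq i\leq d}\colon V\to\A{d}$$
have the same Euler characteristic.
\end{lemma}
\begin{proof}
We use the following result~\cite[\S2.3]{Ac}. Let $\mathcal{F}$ be a locally
constant constructible $\FF_\ell$-sheaf, $\ell\neq p$, on the complement of a
divisor $D$ in a smooth variety. Then there is a dense open set of pairs
$(z,L)$, with $z\in D$ and $L$ a tangent line to the variety at $z$, with this
property: $\mathcal{F}$ has the same Swan conductor at $z$ on all smooth curves
that meet $D$ only at $z$ and have tangent line $L$ there.

By the topological invariance of the \etale{} site, $V$ is the pull-back of a
covering $V'$ along $(x,s)\mapsto(x,s')=(x,s^p)$. Let $\mathcal{F}$ be the direct
image of $\FF_\ell$ from $V'$. Use the coordinates $\sigma=1/s'$ and
$z_i=\sigma^2x_i$, and let $D$ be the divisor $\sigma=0$. The affine line
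$x_i=b_i+c'_is'+c_is'^2$ becomes the curve $z_i=c_i+c'_i\sigma+b_i\sigma^2$. It
meets $D$ at $c$, with tangent direction $(c',1)$. For general $(c,c')$, the Swan
conductor of $\mathcal{F}$ on this line is therefore independent of $b$. We
conclude by the Grothendieck--Ogg--Shafarevich formula.
\end{proof}

The next lemma is a statement on simultaneous normalization, cf.~\cite{Ko}. We
give a direct proof.

\begin{lemma}\label{L:simultaneous}
Let $T=\A{d}$ and let $V\to T\times\A{1}$ be finite and \etale{}. Assume that all
fibers of $V\to T$ have the same Euler characteristic. After a base change
$x_i\mapsto x_i^q$ of $T$, with $q$ a power of $p$, we have $V=C\setminus D$,
where $C\to T$ is a smooth projective curve and $D\to T$ is finite and \etale{}.
\end{lemma}
\begin{proof}
Choose $q$ such that the conclusion holds over a dense open subset
$T_0\subseteq T$. This is possible since it holds over the perfect closure of
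$k(T)$. Let $r$ be the number of boundary points, and $\gamma$ the value of
$\chi(\sO)$, for the compactified fibers over $T_0$. For $t\in T$, let
$\ol{V}_t$ be the smooth compactification of $V_t$.

Let $\Gamma\to T$ be a morphism from a smooth connected curve whose image meets
$T_0$, and let $C_\Gamma$ be the normalization of $\Gamma\times\PP^1$ in
$V_\Gamma$. It is finite and flat over $\Gamma\times\PP^1$. Let $C_t$ be its
fiber at a point over $t\in T$. Then $C_t$ is Cohen--Macaulay and generically
reduced, hence reduced. It has $\chi(\sO_{C_t})=\gamma$ and at most $r$ points at
infinity. Its normalization is $\ol{V}_t$. Write
$\chi(\sO_{\ol{V}_t})=\gamma+\delta$ and let $r_t$ be the number of points of
$\ol{V}_t$ at infinity. Counting branches gives $\delta\geq r_t-r$. By
assumption $2(\gamma+\delta)-r_t=2\gamma-r$, so $r_t-r=2\delta$. Hence
$\delta=0$, that is,
\begin{equation}\label{E:curve-test}
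C_t=\ol{V}_t\quad\text{and}\quad r_t=r.
\end{equation}

In particular, the genera of the components of the curves $\ol{V}_t$ are
bounded. Let $\sO(e)$ denote the pull-back of $\sO_{\PP^1}(e\infty)$. For all
large $e$ and all $t$, the line bundle $\sO(e)$ on $\ol{V}_t$ is very ample and
normally generated, and has no $H^1$. So the spaces
$R_e(t)=H^0(\ol{V}_t,\sO(e))\subseteq\sO(V_t)$ have constant dimension.

Choose generators $g_1,\dots,g_l$ of the $\sO(T)[s]$-module $\sO(V)$. The map
$f\mapsto(\Tr(fg_i))_i$ makes $\sO(V)$ a direct summand of $\sO(T)[s]^l$,
compatibly with base change. It takes $R_e(t)$ to polynomials whose degree is
bounded independently of $t$. Thus $t\mapsto R_e(t)$ is a map to a fixed
Grassmannian. It is a morphism on $T_0$ and, by~\eqref{E:curve-test}, on every
curve $\Gamma$ as above. The closure of its graph over $T_0$ is therefore
bijective over $T$. By Zariski's main theorem, the map is a morphism on $T$.

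We obtain subbundles $\sR_e\subseteq\sO(V)$ with fibers $R_e(t)$. As $T$ is
reduced, the inclusions $\sR_e\sR_{e'}\subseteq\sR_{e+e'}$ can be checked on
fibers. By Nakayama's lemma, $\sO_T\oplus\bigoplus_{i\geq1}\sR_{ie}$ is generated
in degree one. Its $\Proj$ is a flat projective curve $C\to T$ with fibers
$\ol{V}_t$. The section $1\in\sR_e$ cuts out a finite flat divisor, whose
complement is $V$, as is seen on fibers. Let $D$ be the reduction of this
divisor. All its fibers have $r$ points, and it is \etale{} over $T_0$. Over the
henselization of $T$ at a point, $D$ thus splits into $r$ pieces which are finite
and birational over a normal base. So $D\to T$ is \etale{}.
\end{proof}

Let $C_0\to\A{1}$ be the finite \etale{} covering $w^p-w=s^{2p+1}$. The curve
$C_0$ has genus $p(p-1)\geq2$.

\begin{lemma}\label{L:domination}
Let $V\to P$ be a morphism from a smooth affine variety to a proper scheme. There
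is a connected finite \etale{} covering $V'\to V$ such that, for every toroidal
embedding $S\subseteq\ol{S}$ and every morphism $S\to V'$, the composition
$S\to P$ extends to a smooth log blow-up of $\ol{S}$.
\end{lemma}
\begin{proof}
By Lemma~\ref{L:compactification}, there is a closed embedding
$(f_1,\dots,f_l)\colon V\to\A{l}$ such that $V\to P$ extends to the closure of
$V$ in $\PP^l$. Choose $V'$ such that every $f_i$ lifts to a morphism
$V'\to C_0$. After a log blow-up, $\ol{S}$ is smooth. A rational map from a
smooth variety to a complete smooth curve of positive genus is a morphism, by
Weil's extension theorem. So every $f_i$ extends to a morphism
$\ol{S}\to\PP^1$. At a point $s$, the function $f_i$ is then regular or lies in
$\sM_s$. Hence the fractional ideal $(1,f_1,\dots,f_l)$ becomes invertible on a
log blow-up, which we can take to be smooth.
\end{proof}

\begin{proposition}\label{P:tower}
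Let $V\to\A{N}$ be a connected finite \etale{} covering. Then there is an
automorphism $(x_1,\dots,x_N)$ of $\A{N}$ whose Jacobian matrix is the identity,
a connected finite \etale{} covering $W\to V$, and powers $q_1,\dots,q_N$ of $p$,
such that
$$S=W[y_1,\dots,y_N],\qquad y_j=x_j^{1/q_j},$$
has a compactification adapted to $y$.
\end{proposition}
\begin{proof}
We follow the induction of~\cite{dJ}. The case $N=0$ is trivial. Let $s$ be the
last coordinate. After replacing $V$ by a covering, $s$ lifts to $V\to C_0$. The
change of coordinates in Lemma~\ref{L:shear} fixes $s$ and its Jacobian matrix is
the identity. Apply it, and then apply Lemma~\ref{L:simultaneous}. We obtain a
Frobenius base change $T_1\to\A{N-1}$ and a smooth projective curve $C\to T_1$
with $V_{T_1}=C\setminus D$.

Let $C\to T_2\to T_1$ be the Stein factorization. Then $T_2\to T_1$ is finite and
\etale{}. The fibers of $C\to T_2$ have genus at least two, since they dominate
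$C_0$. Let $T_3\to T_2$ be a connected finite \etale{} covering over which $D$
splits into sections and $C$ has a level $\ell$ structure, for some prime
$\ell\geq3$ different from $p$. The resulting pointed curve is the pull-back of a
stable pointed curve over a projective scheme $P$ along a morphism $T_3\to P$,
see~\cite{De2} and~\cite[2.24]{dJ}. Let $T_4\to T_3$ be the covering given by
Lemma~\ref{L:domination}.

Apply the induction hypothesis to $T_4\to T_1\cong\A{N-1}$. This gives
$S'\subseteq\ol{S}{}'$, adapted to functions $y_1,\dots,y_{N-1}$. After a log
blow-up, $\ol{S}{}'$ is smooth and maps to $P$. Let $\ol{S}\to\ol{S}{}'$ be the
pull-back of the stable pointed curve. Put $S=V_{T_1}\times_{T_2}S'$ and $y_N=s$.
By~\ref{F:curves}, the embedding $S\subseteq\ol{S}$ is toroidal and satisfies
condition (b) of Definition~\ref{D:adapted}. The relative dualizing sheaf,
twisted by the marked points, is relatively ample, and $ds$ trivializes it over
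$S$. This gives condition (a).

The automorphism of $T_1$ provided by the induction descends to $\A{N-1}$, by
raising its coefficients to the $q$th power. The Jacobian matrix remains the
identity. Finally, the finite \etale{} covering $y\colon S\to\A{N}$ descends to a
covering $W$ of $V$ by the topological invariance of the \etale{} site.
\end{proof}

\section{The general case}\label{S:general}

Let $U$ be a smooth affine variety of dimension $n\geq1$. Embed $U$ as a closed
subvariety of $\A{N}$, inside an affine hyperplane which does not contain the
origin. Let $E\subseteq\sO_U^N$ be the tangent bundle and let $Q=\sO_U^N/E$ be
the normal bundle. We identify vector bundles with their total spaces, and
$\PP(-)$ denotes a bundle of lines.

By Lemma~\ref{L:compactification}, any compactification of $U$ is dominated by a
projective one, $X$, such that $E$ extends to a subbundle of $\sO_X^N$ and
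$X\setminus U$ is the support of a very ample effective Cartier divisor $H$. We
fix such an $X$ and also write $E$ and $Q$ for the extended bundles.

\begin{lemma}\label{L:normal-bundle}
There is a variety $W$ with finite \etale{} morphisms $W\to Q|_U$ and
$x\colon W\to\A{N}$.
\end{lemma}
\begin{proof}
The position vector $u$ lies nowhere in $E$, so we can write
$\sO_U^N=E\oplus\sO_Uu\oplus K$. This identifies $Q|_U$ with $\A{1}\times K$.
Consider the morphism $x(\lambda,v)=\lambda u+v$ from $Q|_U$ to $\A{N}$. Its
differential maps the vertical tangent bundle isomorphically onto $\sO u\oplus K$.
On the quotients it induces an endomorphism of $E$ of the form
$\lambda+\Sigma(v)$, with $\Sigma(v)$ independent of $\lambda$. So $x$ is
\etale{} on the affine open subset $W$ where $J=\det(\lambda+\Sigma(v))$ is
invertible. Note that $J$ is a monic polynomial in $\lambda$.

Put $\mu=\lambda+J^{-p}$. The morphism $(\mu,v)\colon W\to Q|_U$ is \etale{}. It
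is finite, because $(\lambda-\mu)J^p+1=0$ and $J^{-p}=\mu-\lambda$. Finally, let
$g\colon W\to\A{N}$ be any finite morphism and replace $x_i$ by $x_i+g_i^{pe}$.
This does not change $dx_i$. For large $e$, the new functions together with $1$
generate $\sO(pe)$ on the normalization of $\PP^N$ in $k(W)$ defined by $g$.
Hence they define a finite morphism.
\end{proof}

We trivialize the tangent bundle of $W$ by means of $x$. Let $F\subseteq\sO_W^N$
be the relative tangent bundle of $W\to U$. The morphism $W\to Q$ identifies $F$
with the pull-back of $Q$.

\begin{lemma}\label{L:W-bar}
We can choose $W$ and $x$ as in Lemma~\ref{L:normal-bundle}, a normal projective
compactification $\ol{W}$ of $W$ over $X$, and powers $q_1,\dots,q_N\geq p$ of
$p$, such that:
\begin{enumerate}[\upshape(i)]
\item The normalization $\ol{S}$ of $\ol{W}$ in $S=W[y_1,\dots,y_N]$, where
$y_j=x_j^{1/q_j}$, is adapted to $y$.
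\item The morphism $W\to Q$ extends to $\ol{W}\to\PP(Q\oplus\sO)$.\label{WI:P}
\item $F$ extends to a subbundle $\ol{F}\subseteq\sO_{\ol{W}}^N$. Locally on
$\ol{W}$ there are bases $f_{n+1},\dots,f_N$ of $\ol{F}$ and
$e_{n+1},\dots,e_N$ of $Q$ such that $f_l=m_le_l$ over $W$, and the functions
$m_{l+1}/m_l$ are regular.\label{WI:smith}
\end{enumerate}
\end{lemma}
\begin{proof}
First choose a projective compactification $P$ of $W$ over $X$ on which
\eqref{WI:P} holds, $F$ extends to a subbundle, and the boundary is a Cartier
divisor. Clear the poles of the map $\ol{F}\dashrightarrow Q$ and blow up its
ideals of minors of all sizes. This does not change $W$. Over a local domain, a
square matrix whose ideals of minors are invertible can be diagonalized so that
each entry divides the next. So \eqref{WI:P} and \eqref{WI:smith} hold on $P$.
They persist under pull-back, and they depend on $x$ only through $dx$.

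Now apply Lemma~\ref{L:domination} to $W\to P$, and then
Proposition~\ref{P:tower}. After a log blow-up, we have an adapted
compactification $\ol{S}$ that maps to $P$. Replacing $\ol{S}$ by
$\ol{S}{}^{1/p}$, we get $q_j\geq p$. Let $\ol{W}$ be the variety with the same
underlying space as $\ol{S}$ and with structure sheaf $\sO_{\ol{S}}\cap k(W)$. It
is normal and projective, and it maps to $P$.
\end{proof}

\begin{notation}\label{N:B}
Let $q$ be the largest $q_j$. Let $V=W\times_{Q}(U\times\A{N})$ and let
$\kappa=(\kappa_1,\dots,\kappa_N)\colon V\to\A{N}$ be the projection. Then $V$ is
finite and \etale{} over $U\times\A{N}$. Let $B$ be the closure of $V$ in
$\ol{W}\times\PP^N$.

Locally, choose a basis $e_1,\dots,e_N$ of $\sO_{\ol{W}}^N$ such that
$e_1,\dots,e_n$ is a basis of $E$ defined on $X$ and the other vectors lift the
basis in Lemma~\ref{L:W-bar}~\eqref{WI:smith}. Write $\kappa=\sum\kappa^le_l$.
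Then $\kappa^{n+1},\dots,\kappa^N$ are functions on $W$. By
Lemma~\ref{L:W-bar}~\eqref{WI:P}, the fractional ideal
$(1,\kappa^{n+1},\dots,\kappa^N)$ has a local generator $1/s$. Thus $B$ is locally
$\ol{W}\times\PP^n$, where $\PP^n$ has the affine coordinates
$$\nu_l=s\kappa^l,\qquad 1\leq l\leq n.$$

Let $\Delta\subseteq B$ be the pull-back of the hyperplane at infinity of
$\PP^N$. It is ample over $\ol{W}$. A multiple of the ample divisor in
Definition~\ref{D:adapted} descends to $\ol{W}$. So some ample divisor on $B$ is
supported on $B\setminus V$. The divisor $H+\Delta$ is nef and has support
$B\setminus V$. Adding a multiple of it, we obtain an \emph{ample effective}
Cartier divisor $A$ with support $B\setminus V$. We take $A$ to be $q$ times a
Cartier divisor, and $a$ denotes a local equation of $A$ which is a $q$th power.

Choose $q_0$ such that $q_0\Delta\geq2A$ over $U$. Let $B_1$ be the normalization
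of
$$\Spec_B\sO_B[a\kappa_1^{q_0},\dots,a\kappa_N^{q_0}].$$
This is the part of the normalized blow-up of $A\cap q_0\Delta$ on which
$A-q_0\Delta$ is effective. It does not depend on the choice of linear
coordinates on $\A{N}$. By the choice of $q_0$, its fiber over $U$ is $V$. Hence
\begin{equation}\label{E:supports}
\text{$A$ and $H$ have the same support on $B_1$, namely $B_1\setminus V$.}
\end{equation}
The normalization $\widetilde{B}_1$ of $B_1$ in $V\times_WS$ is locally an open
subset of a log blow-up of $\ol{S}\times\PP^n$. It is toroidal and homeomorphic
to $B_1$. We call the images of its strata the \emph{strata} of $B_1$. We cover
$B_1$ by finitely many affine \emph{charts}, on each of which $e_l$, $s$ and $a$
have been chosen.
\end{notation}

We now make two general choices. Take general linear coordinates
$\kappa_1,\dots,\kappa_N$ on $\A{N}$. Put $m=n+1$ and take general sections
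$\varphi_1,\dots,\varphi_m$ of $\sO_X(H)$, which we also view as functions on
$U$. These sections have no common zero on $X$. By a dimension count, or by
\cite[Thm.~2~(i)]{Kl}, the following holds on every stratum of every chart.
\begin{enumerate}[(G1)]
\item For $0\leq\varrho<i\leq N$, the locus where the linear forms
$\kappa_1,\dots,\kappa_i$ have rank at most $\varrho$ on the span of
$e_1,\dots,e_{\varrho+1}$ has codimension at least $i-\varrho$.
\item If the stratum lies over the hyperplane at infinity of $\PP^n$, then the
locus where $\kappa_1,\dots,\kappa_i$ vanish on the line in $E$ with homogeneous
coordinates $(\nu_1:\dots:\nu_n)$ has codimension at least $i$.
\item The locus where the sections $\varphi_1,\dots,\varphi_l$ vanish has
codimension at least $l$.
\end{enumerate}

\begin{definition}\label{D:Z1}
Let $M$ be a multiple of $q$. Let $Z_1^\circ=V\times\A{Nm}$, where the second
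factor has coordinates $\eta_{jl}$ for $1\leq j\leq N$ and $1\leq l\leq m$. Put
$$\tau_{jl}=\varphi_l^Mx_j-\eta_{jl}^{q_j}.$$
Let $B_2$ be the vector bundle $\Spec_{B_1}\sO_{B_1}[a\tau_{jl}]$ and let $Z_1$ be
its normalization in $k(Z_1^\circ)$. The morphism $Z_1\to B_2$ is finite and
purely inseparable, and $Z_1^\circ=Z_1\setminus A$.

Put $c=N+Nm+1$ and order the coordinates as
$$(\zeta_1,\dots,\zeta_{c-1})=
(\kappa_1,\dots,\kappa_N,\eta_{11},\dots,\eta_{1m},\eta_{21},\dots,\eta_{Nm}).$$
They define a finite \etale{} morphism $Z_1^\circ\to U\times\A{c-1}$. Let
$\partial_1,\dots,\partial_{c-1}$ be the dual $\sO_U$-linear derivations. An
\emph{$i$-integral} is a function killed by $\partial_j$ for all $j>i$. We use
this term also for functions on the completions of $Z_1$ with poles along $A$.
\end{definition}

Functions on $U$, the coordinates $\zeta_1,\dots,\zeta_i$ and all $p$th powers
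are $i$-integrals. The $i$-integrals form a ring.

\begin{lemma}\label{L:Z1-toroidal}
For large $M$, the embedding $Z_1^\circ\subseteq Z_1$ is toroidal, and its strata
are the preimages of the strata of $B_1$.
\end{lemma}
\begin{proof}
Let $z\in Z_1$ be a boundary point. Choose a chart containing its image and an
index $h$ such that $\varphi_h$ generates $\sO(H)$ there. Put
$\theta=1/\varphi_h$ and $\varpi=\theta^M/a$. By~\eqref{E:supports}, $\varpi$ is
divisible by any given power of $a$ when $M$ is large. The functions
$$\xi_j=a\tau_{jh},\qquad
\xi_{jl}=a\bigl((\theta\varphi_l)^M\tau_{jh}-\tau_{jl}\bigr)\quad(l\neq h)$$
are fiber coordinates on $B_2$. Put
$$\hat{y}_j=\theta^{M/q_j}\eta_{jh},\qquad
\hat{\eta}_{jl}=a^{1/q_j}\bigl(\eta_{jl}-(\theta\varphi_l)^{M/q_j}\eta_{jh}\bigr)
\quad(l\neq h).$$
These functions generate $k(Z_1)$ over $k(B_2)$, and
\begin{equation}\label{E:roots}
\hat{y}_j^{q_j}=x_j-\varpi\xi_j,\qquad\hat{\eta}_{jl}^{q_j}=\xi_{jl}.
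\end{equation}

Let $R$ be the complete local ring of $B_2$ at the image of $z$. The functions
$(x,\nu)$ are \etale{} coordinates on the chart outside $A$. For large $M$,
Lemma~\ref{L:taylor} gives a continuous endomorphism $\alpha$ of $R$, congruent
to the identity modulo $a^2$, such that
$$\alpha(x_j)=x_j-\varpi\xi_j,\quad\alpha(\nu_l)=\nu_l,\quad
\alpha(\xi_j)=\xi_j,\quad\alpha(\xi_{jl})=\xi_{jl}.$$
One $M$ works for all $z$, since there are finitely many charts and indices $h$.
As $\alpha$ is the identity on the cotangent space, it is an automorphism. It
preserves the ideal $(a)$.

Normalization commutes with completion. So the normalization of $R$ in the
extension obtained by adjoining all $x_j^{1/q_j}$ and $\xi_{jl}^{1/q_j}$ is a
complete local ring of $\widetilde{B}_1\times\A{Nm}$. By~\eqref{E:roots},
$\alpha$ extends to an isomorphism from this ring onto $\widehat{\sO}_{Z_1,z}$
which preserves the boundary and takes $y_j$ to $\hat{y}_j$. This proves the
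first statement. The second follows since $\alpha$ is the identity modulo $a$.
\end{proof}

We keep the notation of this proof. Let $\ol{s}\in\ol{S}$ and $\ol{\nu}\in\PP^n$
be the points determined by $z$. By~\ref{F:blowup}, the isomorphism $\alpha$
gives a decomposition
\begin{equation}\label{E:decomposition}
\Olog(z)=\Olog(\ol{s})\oplus\Olog(\ol{\nu})\oplus\langle d\xi_j\rangle
\oplus\langle d\hat{\eta}_{jl}\rangle.
\end{equation}
We write $O(\varpi^j)$ for an element of $a^{-C}\varpi^jR$, where $C$ is
independent of $M$ and $z$. Let $f$ be a fixed rational function on $W$ which is
regular, outside $A$, on an open subset of the chart containing the image of $z$.
Then
\begin{equation}\label{E:alpha}
d\alpha(f)=0,\qquad
f-\alpha(f)=\varpi\sum_j\frac{\partial f}{\partial x_j}\xi_j+O(\varpi^2).
\end{equation}
The first identity holds because every $\alpha(x_j)$ is a $p$th power on $Z_1$.
The second is Taylor's formula. In particular, $\alpha(f)$ is a $0$-integral. So
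is $\varpi$, which is a $p$th power. If $f$ is moreover regular at $z$, then $df$
vanishes in $\Olog(z)$, since this is true for every multiple of $a$.

Let $\rho_i(z)$ be the dimension of the subspace of $\Olog(z)$ spanned by the
forms $\dlog g$, where $g\in\sM_z$ is an $i$-integral. This subspace contains
$dg$ for every regular $i$-integral $g$, as we see by adding a constant to $g$.

\begin{lemma}\label{L:rank}
For large $M$ the following holds. For $0\leq i\leq c-1$, every boundary stratum
$T$ of $Z_1$ is a finite union of locally closed subsets $T'$ such that
$$\rho_i(z)\geq n+i-(\dim T-\dim T')\quad\text{for all $z\in T'$.}$$
\end{lemma}
\begin{proof}
Let $b\in B_1$ be the image of $z$. The auxiliary functions chosen below live on
a Zariski neighborhood of $b$ and do not depend on $M$. As $B_1$ is noetherian,
finitely many choices suffice, up to constant linear combinations. We can
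therefore take $M$ so large that all terms $O(\varpi)$ are divisible by $a$. By
Lemma~\ref{L:Z1-toroidal}, the bounds (G1)--(G3) also hold on $T$.

\emph{The case $i<N$.} Let $\varrho\leq i$ be the largest integer such that
$\kappa_1,\dots,\kappa_i$ have rank $\varrho$ on the span of
$e_1(b),\dots,e_\varrho(b)$. We show that $\rho_i(z)\geq n$ always, and that
$\rho_i(z)\geq n+\varrho$ outside the locus in (G2). By (G1) and (G2), this is
enough.

We first find $\max(n,\varrho)$ independent differentials of $i$-integrals in the
summand $\langle d\xi_j\rangle$ of~\eqref{E:decomposition}. Suppose that
\begin{equation}\label{E:form}
\omega=\sum_lg_l\,dh_l=\sum_j\omega_j\,dx_j,
\end{equation}
where $g_l$ and $h_l$ are functions on $W$ as in~\eqref{E:alpha}, the $h_l$ are
$i$-integrals, and the $\omega_j$ are regular on $\ol{W}$ at the image of $b$.
By~\eqref{E:alpha},
$$\varpi^{-1}\sum_l\alpha(g_l)\bigl(h_l-\alpha(h_l)\bigr)
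=\sum_j\omega_j\xi_j+O(\varpi).$$
This is a regular $i$-integral whose differential at $z$ is
$\sum\omega_j(b)\,d\xi_j$. So we need forms of type~\eqref{E:form} that are
linearly independent at $b$ in the basis $dx_j$.

The annihilator $\ol{F}{}^\perp$ of $\ol{F}$ is a subbundle of rank $n$. Over $W$
it is generated by differentials of functions on $U$. A local basis of it gives
$n$ forms as required.

Assume that $\varrho>n$. The linear combinations of $\kappa_1,\dots,\kappa_i$
that vanish on $E$ then form a vector bundle on $X$ near the image of $b$. Let
$\lambda_1,\dots,\lambda_{i-n}$ be a local basis. Each $\lambda_j$ is a linear
form on $Q$, and thus a function on $W$. It is an $i$-integral, and the
restriction of $d\lambda_j$ to $F\cong Q$ is the linear form $\lambda_j$. By the
definition of $\varrho$, for each $l$ with $n<l\leq\varrho$ there is an
$\sO_{\ol{W}}$-linear combination of the $\lambda_j$ of the form
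$$\kappa^l+\sum_{l'>\varrho}g_{ll'}\kappa^{l'},\qquad\text{$g_{ll'}$ regular.}$$
Divide it by $m_l$. By Lemma~\ref{L:W-bar}~\eqref{WI:smith}, we obtain a regular
linear form on $\ol{F}$. It has the value $1$ on $f_l$ and the value $0$ on the
other $f_{l'}$ with $l'\leq\varrho$. Extend it to a regular linear form on
$\sO_{\ol{W}}^N$. Over $W$, the extension differs from a combination of the
$d\lambda_j$ by a section of $F^\perp$, so it is of type~\eqref{E:form}. These
$\varrho-n$ forms are independent modulo $\ol{F}{}^\perp$ at $b$.

Next, outside the locus in (G2), we find $\min(n,\varrho)$ independent
differentials in the summand $\Olog(\ol{\nu})$. Let $\lambda$ be a constant linear
combination of $\kappa_1,\dots,\kappa_i$. As a function on $V$, it is
$s^{-1}\sum_{l\leq n}\gamma_l\nu_l+\psi$, where $\gamma_l=\lambda(e_l)$ is regular
on $X$ and $\psi$ is a function on $W$. Then
$$G=\alpha(s)\bigl(\lambda-\alpha(\psi)\bigr)
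=\bigl(1+O(\varpi)\bigr)\sum_{l\leq n}\gamma_l\nu_l+O(\varpi)$$
is an $i$-integral. Recall that $d\gamma_l$ vanishes in $\Olog(z)$. If $\ol{\nu}$
is a finite point, then $G$ is regular and its differential at $z$ is
$\sum\gamma_l(b)\,d\nu_l$. Otherwise we may assume that all $\nu_l/\nu_1$ are
regular at $\ol{\nu}$. The forms $d\nu_l/\nu_1$ are then a basis of
$\Olog(\ol{\nu})$. As we are outside the locus in (G2), $G/\nu_1$ is a unit for
all $\lambda$ outside a hyperplane. For such $\lambda$ we have $G\in\sM_z$, and
$\dlog G$ is a non-zero multiple of $\sum\gamma_l(b)\,d\nu_l/\nu_1$ at $z$. In
both cases the claim follows, since the vectors $(\gamma_l(b))_{l\leq n}$ span a
space of dimension at least $\min(n,\varrho)$.

\emph{The case $i\geq N$.} Write $i=N+jm+l$ with $0\leq l<m$. All functions on
$V$, and $\xi_1,\dots,\xi_N$, are $i$-integrals. They give the second and third
summands of~\eqref{E:decomposition}, of total dimension $n+N$. For $j'\leq j$,
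the functions $\hat{y}_{j'}$ and $\hat{\eta}_{j'l'}$ are $i$-integrals. The
latter give $j(m-1)$ basis vectors of the fourth summand. If
$g\in\sM_{\ol{s}}$ is killed by
$\partial/\partial y_{j+1},\dots,\partial/\partial y_N$, then $d\alpha(g)$ is a
combination of $d\hat{y}_1,\dots,d\hat{y}_j$, so $\alpha(g)$ is an $i$-integral.
Since $\ol{S}$ is adapted, this gives $j$ independent elements of the first
summand. Thus $\rho_i(z)\geq n+N+jm=n+i-l$.

If one of the sections $\varphi_1,\dots,\varphi_l$ is non-zero at $b$, then we
can choose $h\leq l$. In this case $\hat{y}_{j+1}$ is also an $i$-integral, and
so are the $l-1$ functions $\hat{\eta}_{j+1,l'}$ with $l'\leq l$ and $l'\neq h$.
The same argument gives $\rho_i(z)\geq n+i$. We conclude by (G3).
\end{proof}

Fix $M$ as in Lemmas~\ref{L:Z1-toroidal} and~\ref{L:rank}. For transversality we
need differentials along the strata, rather than logarithmic differentials. We
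obtain enough of them as in Example~\ref{E:tangency}.

\begin{definition}
Let $q'$ be a power of $p$ which divides none of the multiplicities of $A$ along
the boundary divisors of $Z_1$. Let $Z^\circ=Z_1^\circ\times\Gm$ and let
$\zeta_c=t$ be the new coordinate, with dual derivation $\partial_c$. Let $Z$ be
the normalization of
$$\Spec_{Z_1}\sO_{Z_1}[at^{q'},at^{-q'}]$$
in $k(Z^\circ)$. It has dimension $n+c$, and $Z^\circ=Z\setminus A$. An
$i$-integral on $Z$ is a function killed by $\partial_{i+1},\dots,\partial_c$.
\end{definition}

\begin{lemma}\label{L:extra-variable}
The embedding $Z^\circ\subseteq Z$ is toroidal. For a point $z$ of a boundary
stratum $T$, let $d_i(z)$ be the dimension of the subspace of the cotangent space
$T^*_zT$ spanned by the differentials of the $i$-integrals in
$\widehat{\sO}_{Z,z}$. For $0\leq i\leq c-1$, the stratum $T$ is a finite union
of locally closed subsets $T'$ such that
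$$d_i(z)\geq\dim T'-c+i+1\quad\text{for all $z\in T'$.}$$
\end{lemma}
\begin{proof}
Near the image $z_1$ of $z$, the variety $Z_1$ is modeled on the toric variety of
a cone $\sigma$, and $a$ is a unit times a monomial. This monomial defines a
linear form $\chi$ which is positive on $\sigma\setminus\{0\}$. Then $Z$ is
modeled on the toric variety of the cone
$$\{(v,w)\in\sigma\times\mathbb{R}:\ q'|w|\leq\chi(v)\}.$$
So $Z$ is toroidal, the map $\Olog(z_1)\to\Olog(z)$ is injective, and $T$ is flat
over a boundary stratum of $Z_1$. By Lemma~\ref{L:rank}, $T$ is therefore a
finite union of subsets $T'$ on which $\rho_i(z_1)\geq n+i-(\dim T-\dim T')$.

The rays of the new cone are spanned by the vectors $(v,\pm\chi(v)/q')$, where
$v$ is the primitive generator of a ray of $\sigma$. By the choice of $q'$, the
first component of the primitive generator of such a ray is divisible by $p$.
Hence every element of $\sM_{z_1}$ has order divisible by $p$ along each boundary
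divisor through $z$. Let $r=n+c-\dim T$. It follows that the image of $\sM_{z_1}$
in $(\sM_z/\widehat{\sO}{}^{\times}_{Z,z})\otimes\FF_p\cong\FF_p^r$ has dimension
at most $r-1$.

Take $\rho_i(z_1)$ elements of $\sM_{z_1}$ which are $i$-integrals and have
independent logarithmic differentials. After a multiplicative change of basis
which is invertible modulo $p$, all but at most $r-1$ of them are of the form
$g^pu$, with $g\in\sM_z$ and $u$ a unit. These units are $i$-integrals, and their
differentials are independent in $T_z^*T\subseteq\Olog(z)$. Thus
$d_i(z)\geq\rho_i(z_1)-r+1$, which gives the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main} (algebraically closed field, $X$ as above)]
We prove \eqref{TI:etale} and \eqref{TI:snc}.

We first compactify $Z$. Consider the functions
\begin{equation}\label{E:mu}
\kappa_j^{q_0},\qquad\tau_{jl},\qquad t^{q'},\qquad t^{-q'}.
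\end{equation}
By construction they define a finite morphism from $Z$ to the vector bundle
$\sO_B(A)^{\oplus(c+1)}$. Let $\ol{Z}$ be the normalization, in $k(Z)$, of the
closure of its image in $\PP(\sO_B(A)^{\oplus(c+1)}\oplus\sO_B)$. Then $\ol{Z}$ is
projective, and $Z$ is the complement of the Cartier divisor $H_\infty$ at
infinity, which is ample over $B$. The functions~\eqref{E:mu} are sections of
$\sO(A+H_\infty)$ without common zeros on $H_\infty$. Choose $\beta\geq2$ such
that $L=\beta A+H_\infty$ is ample. Its support is $\ol{Z}\setminus Z^\circ$.

Let $\sI_i\subseteq\sO_{\ol{Z}}$ be the sheaf of $i$-integrals. It is the kernel
of an $\sO_{\ol{Z}}^p$-linear map. So it is a coherent $\sO_{\ol{Z}}^p$-module,
and its formation commutes with completion. Let $e$ be a multiple of $p$ so large
that each $\sO_{\ol{Z}}^p$-module $\sI_i(eL)$ is globally generated and each
$\zeta_j$ is a section of $\sO(eL)$. Let $\mu_1,\dots,\mu_{c-1}$ be the functions
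$\kappa_j^{q_0}$ and $\tau_{jl}$. For $f_j\in H^0(\ol{Z},\sI_{j-1}(eL))$, put
\begin{align*}
\sigma_j&=\zeta_j+\mu_j^{\beta e}+f_j\qquad(1\leq j<c),\\
\sigma_c&=t+t^{q'\beta e}+t^{-q'\beta e}+f_c.
\end{align*}
These are sections of $\sO(\beta e(A+H_\infty))$, which agrees with $\sO(eL)$ on
$Z$. Let $Y\subseteq\ol{Z}$ be their zero scheme and let $Y^\circ=Y\cap Z^\circ$.

\emph{The scheme $Y$ is contained in $Z$.} As $\beta\geq2$, the terms $\zeta_j$
and $f_j$ vanish on $H_\infty$. At a point of $H_\infty$, one of the
sections~\eqref{E:mu} is non-zero. The sections $t^{q'}$ and $t^{-q'}$ are not
both non-zero there, since their product is the function $1$. So some $\sigma_j$
is non-zero.

\emph{The morphism $Y^\circ\to U$ is finite, \etale{} and surjective.} We have
$\partial_j\sigma_j=1$ and $\partial_i\sigma_j=0$ for $i>j$. Hence
$(\sigma_1,\dots,\sigma_c)\colon Z^\circ\to U\times\A{c}$ is \etale{}.
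By~\eqref{E:supports}, the preimage of $U$ in $Z$ is $Z^\circ$. By the previous
paragraph, $(1:\sigma_1:\dots:\sigma_c)$ therefore defines a proper morphism
$\ol{Z}\times_XU\to U\times\PP^c$ under which the preimage of $U\times\A{c}$ is
$Z^\circ$. So $Z^\circ\to U\times\A{c}$ is finite, \etale{} and surjective. The
scheme $Y^\circ=Y\times_XU$ is the preimage of $U\times\{0\}$.

\emph{For general $f_1,\dots,f_c$, the scheme $Y$ is transversal to all strata.}
This has been shown for the open stratum. Fix a boundary stratum $T$, an index
$j$, a subset $T'$ as in Lemma~\ref{L:extra-variable} with $i=j-1$, and a point
$z\in T'$. Trivialize $\sO(eL)$ near $z$ by the $p$th power $a^{-\beta e}$. By
global generation, the space of all $f_j$ has the same image in
$\sO_{T,z}/\mathfrak{m}_z^2$ as the completed stalk of $\sI_{j-1}$. This image
contains the constants and has dimension $1+d_{j-1}(z)$. In particular, the
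values $f_1(z),\dots,f_c(z)$ are arbitrary. Consider the set of
$(f_1,\dots,f_c)$ such that $z\in Y$ and such that $d\sigma_j$ lies in the span of
$d\sigma_1,\dots,d\sigma_{j-1}$ in $T_z^*T$. Its codimension is at least
$$c+d_{j-1}(z)-(j-1)\geq\dim T'+1.$$
So a general $(f_1,\dots,f_c)$ lies in this set for no $z\in T'$. There are
finitely many choices of $T$, $j$ and $T'$, and the claim follows.

By~\ref{F:transversal}, the scheme $Y$ is normal and $Y^\circ\subseteq Y$ is
toroidal on each connected component. Choose one component. By~\ref{F:blowup}, it
has a smooth projective modification $X'$, which is an isomorphism over $Y^\circ$
and whose boundary is a strict normal crossings divisor. Then $X'\to X$ is the
required alteration.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main} (general case)]
We may assume that $\dim U\geq1$. By Nagata's theorem and a blow-up, $X$ is the
complement of a Cartier divisor in a proper variety $\ol{X}$. Let $U_2$ be a
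connected component of $U_1\otimes_k\ol{k}$, where $U_1=U$ if no covering is
given. By Lemma~\ref{L:compactification}, $U_2$ has a compactification of the
kind used above which maps to $\ol{X}$ and to $P$. Since $U_2$ is finite over
$U\otimes_k\ol{k}$, it is the preimage of $U$ in this compactification. Apply the
case that we have proved. The resulting data descend to a finite extension of
$k$, which is \etale{} over $k$. We obtain $\ol{X}{}'\to\ol{X}$, and we let $X'$ be
the preimage of $X$.
\end{proof}

\section{Applications}\label{S:applications}

In this section $k$ is a perfect field of characteristic $p$. We say that a
smooth variety has a \emph{good compactification} if it is the complement of a
strict normal crossings divisor in a smooth projective variety. By
Theorem~\ref{T:main}~\eqref{TI:cofinal}, the coverings with a good
compactification are cofinal among the connected finite \etale{} coverings of a
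smooth affine variety.

\begin{corollary}
Let $\mathcal{F}$ be a lisse $\ol{\mathbb{Q}}_\ell$-sheaf, $\ell\neq p$, on a
smooth affine variety $U$. There is a connected finite \etale{} covering of $U$
with a good compactification along whose boundary $\mathcal{F}$ is tamely
ramified.
\end{corollary}
\begin{proof}
The monodromy group has an open pro-$\ell$ subgroup. Take the corresponding
covering as $U_1$ in Theorem~\ref{T:main}.
\end{proof}

\begin{corollary}
Let $X$ be a quasi-projective variety of dimension $n$. There are $n+1$ smooth
alterations of $X$ such that every smooth point of $X$ has a neighborhood over
which one of them is finite and \etale{}.
\end{corollary}
\begin{proof}
The smooth locus is a union of $n+1$ affine open subsets. Indeed, choose these
successively so that each contains the generic points of the part not yet
covered.
\end{proof}

The hypercoverings obtained from de Jong's theorem are proper hypercoverings.
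For an affine variety we now obtain \etale{} ones. These compute the cohomology
of every \etale{} sheaf, including the coherent ones.

\begin{theorem}
Let $U$ be a non-empty smooth affine open subset of a proper variety $X$. There
is a simplicial $X$-scheme $X_\bullet$ such that $U_\bullet=X_\bullet\times_XU$
is a hypercovering of $U$ by finite \etale{} $U$-schemes, every $X_i$ is smooth
and projective, and every $X_i\setminus U_i$ is a strict normal crossings
divisor.
\end{theorem}
\begin{proof}
We build a split simplicial scheme by induction, as in~\cite[6.2]{De1}. Let $X_0$
be given by Theorem~\ref{T:main}. Suppose that $X_\bullet$ has been constructed up
to degree $i$. The term of degree $i+1$ of its coskeleton over $X$ is proper, and
its restriction to $U$ is finite and \etale{} over $U$. Each connected component
of this restriction is a smooth affine variety. Apply Theorem~\ref{T:main} to
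each of them, inside its closure, and take the disjoint union of the results as
the non-degenerate part of $X_{i+1}$.
\end{proof}

\appendix

\section{Toroidal embeddings}\label{A:toroidal}

Let $k$ be algebraically closed. A dense open subset $Z^\circ$ of a normal
variety $Z$ is a \emph{toroidal embedding} if, at every closed point, the
completion of the pair $(Z,Z^\circ)$ is isomorphic to a completion of a toric
variety with its torus. By Artin approximation~\cite{Ar}, it is equivalent to ask
for \etale{}-local isomorphisms. It is also equivalent that $Z$ is log smooth for
the log structure given by the boundary $Z\setminus Z^\circ$~\cite{Ka}. The torus
orbits define a finite partition of $Z$ into smooth connected \emph{strata}. We
regard $\PP^n$ as toroidal with the hyperplane at infinity as its boundary.

Let $z$ be a closed point of a stratum $T$ of codimension $r$. We write $\sM_z$
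for the group of units on $\Spec(\widehat{\sO}_{Z,z})\times_ZZ^\circ$. Its
elements are the products of a monomial and a unit of $\widehat{\sO}_{Z,z}$, and
$\sM_z/\widehat{\sO}{}^\times_{Z,z}\cong\mathbb{Z}^r$. We write $\Olog(z)$ for
the fiber at $z$ of the sheaf of logarithmic differentials. It has dimension
$\dim Z$ and is spanned by $\dlog\sM_z$. The differentials of regular functions
span a subspace of it which is canonically $T_z^*T$.

A \emph{log blow-up} is the normalized blow-up of a non-zero coherent ideal which
is generated by elements of $\sM_z$ at every point $z$, or a composition of such
morphisms. We use the following facts.
\begin{enumerate}
\renewcommand{\theenumi}{(T\arabic{enumi})}
\renewcommand{\labelenumi}{\theenumi}
\item A log blow-up is toroidal, is an isomorphism over $Z^\circ$, and induces
isomorphisms on the spaces $\Olog$. There is a log blow-up which is smooth and
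whose boundary is a strict normal crossings divisor, see~\cite{Ni}
and~\cite[Exp.~VIII]{ILO}.\label{F:blowup}
\item Let $C\to Z$ be a stable pointed curve which is smooth over $Z^\circ$. Then
the complement of the marked points in $C\times_ZZ^\circ$ is a toroidal embedding
in $C$, and pull-back is injective on the spaces $\Olog$. Indeed, a node has a
local equation $uv=g$ with $g\in\sM_z$, cf.~\cite[3.3]{dJ}.\label{F:curves}
\item Let $Y\subseteq Z$ be locally defined by $c$ equations. Assume that at each
point $z\in Y$ their differentials are independent in $T_z^*T$. Then $Y$ is
normal and $Y\cap Z^\circ\subseteq Y$ is toroidal on each connected component.
Indeed, $\widehat{\sO}_{Z,z}\cong k[[P]][[w_1,\dots,w_{\dim T}]]$ for a toric
monoid $P$ without non-trivial units, and the equations can be taken as
$w_1,\dots,w_c$.\label{F:transversal}
\end{enumerate}

\section{Two auxiliary results}\label{A:auxiliary}

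\begin{lemma}\label{L:compactification}
Let $V\to P$ be a morphism from an affine variety to a proper scheme. It extends
to a projective compactification of $V$ whose boundary is the support of a very
ample effective Cartier divisor.
\end{lemma}
\begin{proof}
Let $V_1$ be the projective closure of $V$ for some closed embedding in an affine
space, and let $H_1$ be its hyperplane section at infinity. The closure of the
graph in $V_1\times P$ is proper over $V_1$ and an isomorphism over $V$. It is
therefore dominated by a blow-up of $V_1$ with center outside
$V$~\cite[Cor.~5.7.12]{RG}. If $D$ is the exceptional divisor, then $lH_1-D$ has
the required properties for large $l$.
\end{proof}

The following lemma is a form of Eisenstein's theorem on the denominators of
algebraic power series.

\begin{lemma}\label{L:taylor}
Let $R_0$ be a finitely generated $k$-domain, let $a\in R_0$ be non-zero, and let
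$g=(g_1,\dots,g_d)$ be \etale{} coordinates on $\Spec R_0[1/a]$. Let
$$\Theta\colon R_0[1/a]\to R_0[1/a][[\varepsilon_1,\dots,\varepsilon_d]]$$
be the unique $k$-algebra homomorphism which is the identity modulo $\varepsilon$
and satisfies $\Theta(g)=g+\varepsilon$. Then there is an integer $C$ such that,
after the substitution $\varepsilon=a^C\varepsilon'$,
$$\Theta(f)-f\in a^2(\varepsilon')R_0[[\varepsilon']]
\quad\text{for all $f\in R_0$.}$$
\end{lemma}
\begin{proof}
Write $R_0[1/a]=k[g][Y_1,\dots,Y_l]/(P_1,\dots,P_l)$ with invertible Jacobian
matrix~\cite[Tag 00U9]{St}. Let $y$ be the image of $Y$ and put $w=\Theta(y)-y$.
Inverting the Jacobian matrix, we get an equation $w=\Phi(\varepsilon,w)$. Here
$\Phi$ is a vector of polynomials over $R_0[1/a]$, each of whose terms has
positive degree in $\varepsilon$ or degree at least two in $w$. Choose $C_1$ such
that $a^{C_1}\Phi$ has coefficients in $R_0$. After the substitutions
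$w=a^{C_1}w'$ and $\varepsilon=a^{2C_1}\varepsilon'$, the equation for $w'$ has
the same shape and has coefficients in $R_0$. Solving it recursively shows that
$w'$ has entries in $R_0[[\varepsilon']]$.

Every $f\in R_0$ is a polynomial in $g$ and $y$. Hence the power of $a$ in the
denominator of the coefficient of $\varepsilon^I$ in $\Theta(f)$ grows at most
linearly with $|I|$. For large $C$, the conclusion thus holds for a finite set of
generators of $R_0$, and then for all $f$.
\end{proof}

\end{document}
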